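\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ns}{\slashed{\nabla}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\br}{\mathbf r}
\newcommand{\bl}{\mathbf l}
\newcommand{\bs}{\mathring b\mathring\sigma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Constructing global centered rarefaction waves for the multi-dimensional compressible Euler equations}
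\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper treats the long-time motion of a bounded body of ideal gas, of arbitrary smooth shape, whose density jumps to zero at its boundary. For all dimensions $d\ge2$ and all $1<\gamma<3$, we prove that a dilute expanding body launches a global solution of the Euler equations, provided that the velocity gradient along the boundary is close to a symmetric matrix whose eigenvalues satisfy an explicit pinching condition. In this solution a centered rarefaction wave joins a smooth core to the vacuum for all time. No symmetry of the flow is assumed, vorticity and entropy are allowed, and the solution is unique among bounded admissible weak solutions. We also prove that some pinching is necessary: for a sufficiently anisotropic linear expansion the wave breaks down in finite time, however dilute the gas is. The proof solves a singular characteristic initial value problem from an infinitely long sound cone up to the vacuum.
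\end{abstract}

\tableofcontents

\section{Introduction to the free expansion problem for Euler equations}

We consider an ideal gas in $\R^d$, $d\ge2$. Its density $\rho$, velocity $v$ and entropy $s$ obey
\begin{equation}\label{euler}
\begin{cases}
(\p_t+v\cdot\nabla)\rho=-\rho\dv v,\\
(\p_t+v\cdot\nabla)v=-\rho^{-1}\nabla p,\\
(\p_t+v\cdot\nabla)s=0,
\end{cases}
\qquad p=\frac1\gamma\rho^\gamma e^s,\quad 1<\gamma<3.
\end{equation}
The sound speed is given by $c^2=\rho^{\gamma-1}e^s$. We write $a=\frac{\gamma-1}2\in(0,1)$.

\subsection{Sound cones and centered rarefaction waves}

A hypersurface $\{\phi=0\}$ is characteristic for sound waves if $(\p_t\phi+v\cdot\nabla\phi)^2=c^2|\nabla\phi|^2$ on it. Suppose that a uniform gas at rest, with sound speed $c_0$, fills $\{x^1<0\}$ and that the other half-space is empty. The jump is resolved by the centered rarefaction wave
\begin{equation}\label{plane}
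c=\frac{a}{1+a}\Big(\frac{c_0}a-\frac{x^1}t\Big),\qquad v^1=\frac{c_0-c}a,\qquad -c_0t\le x^1\le\frac{c_0}at.
\end{equation}
The wave lies between a characteristic hypersurface and a vacuum front. For a bounded body, the former becomes an incoming sound cone $C_0$, on which the solution is determined by the smooth flow in the core. Finding the wave is then a characteristic initial value problem, singular at $t=0$ and degenerate at the vacuum.

\subsection{The problem and the results}

Let $\Omega\subset\R^d$ be a bounded open set with smooth boundary $\Gamma$ and outer unit normal $n$. It need not be convex or connected. Let $v_*$ be a smooth vector field on $\R^d$. We use the following hypotheses.
\begin{itemize}
\item[(H1)] $\nabla v_*$ and all its derivatives are bounded, and its symmetric part is uniformly positive definite.
\item[(H2)] $\nabla v_*$ is symmetric at each point of $\Gamma$.
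\item[(H3)] At each point of $\Gamma$, the extreme eigenvalues of $\nabla v_*$ satisfy
\[
\frac{\lambda_{\max}}{\lambda_{\min}}<\Big(1+\sqrt{\frac{(d-1)(\gamma-1)}{3-\gamma}}\Big)^2.
\]
\end{itemize}
The bound in (H3) equals $4$ for the monatomic gas ($d=3$, $\gamma=\frac53$) and for shallow water ($d=2$, $\gamma=2$). Fix arbitrary $\mathring\rho,\mathring v,\mathring s\in C^\infty(\overline\Omega)$ with $\mathring\rho>0$ on $\overline\Omega$. We take the data
\begin{equation}\label{data}
\rho_0=\e^{1/a}\mathring\rho\,\mathbf 1_\Omega,\qquad v_0=v_*+\eta\mathring v,\qquad s_0=\mathring s .
\end{equation}
Thus the initial sound speed in $\Omega$ is $c_0=\e\mathring c$, where $\mathring c$ is that of $(\mathring\rho,\mathring s)$.

\begin{theorem}[Rough version of the main result]\label{rough}
Assume (H1)--(H3). For all sufficiently small $\e>0$ and $\eta\ge0$, the data \eqref{data} launch a solution of \eqref{euler} on $[0,\infty)\times\R^d$ such that
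\begin{itemize}
\item[1)] it consists of a smooth core, a centered rarefaction wave and the vacuum, and no shock ever forms;
\item[2)] the vacuum front is $\{y+t(v_0+\frac2{\gamma-1}c_0n)(y):y\in\Gamma\}$, and $t^d\rho(t,t\,\cdot)$ converges uniformly as $t\to\infty$;
\item[3)] it is the only bounded admissible weak solution with these data.
\end{itemize}
\end{theorem}

\begin{theorem}[Rough version of the breakdown result]\label{rough2}
For every $d\ge2$ and $1<\gamma<3$, there is a linear field $v_*$ satisfying (H1) and (H2) for which the rarefaction wave of a uniform ball loses regularity in finite time, for every small $\e>0$.
\end{theorem}

\begin{remark}
The equations are invariant under $(t,v,c)\mapsto(t/\lambda,\lambda v,\lambda c)$. Taking $v_*=x$ and $\e=\eta=1/\lambda$, we see that \emph{arbitrary} smooth data on $\overline\Omega$ with positive density launch a global solution once $\lambda x$ is added to the velocity, with $\lambda$ large.
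\end{remark}

\begin{remark}
The vorticity may be large inside $\Omega$, and it is $O(\eta)$ on $\Gamma$. We do not claim that the constant in (H3) is optimal. We do not treat a uniform body released from rest, for which $C_0$ itself focuses in finite time.
\end{remark}

\subsection{Motivations}

Wang, Yu and Yu \cite{WYY} constructed characteristic data for the three dimensional Euler equations, together with all transversal derivatives, for as long as certain nonlinear transport equations can be solved. They proposed this as a tool for long-time dynamics, in analogy with Christodoulou's work \cite{C09} in general relativity. To use it in that way one must control the jets on an infinitely long cone, and then solve the equations far from the cone. We carry out both steps for a problem that is characteristic by nature.

The problem also belongs to the program on rarefaction fronts proposed by Majda \cite{Majda}. In one dimension a rarefaction wave lasts forever. Theorems \ref{rough} and \ref{rough2} show that in higher dimensions a wave of maximal strength can last forever, but that an expanding background does not guarantee it.

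\subsection{Earlier works}

Multi-dimensional rarefaction waves away from vacuum were first constructed by Alinhac \cite{Al}. Luo and Yu \cite{LY} obtained estimates without loss of derivatives, and Jia and Luo \cite{JL1} added vorticity. The sudden expansion into vacuum was studied under symmetry by Greenspan and Butler \cite{GB}, and by power series by Bautin and Deryabin \cite{BD}; the constant velocity of the front goes back to these works. Recently Jia and Luo \cite{JL2} constructed multi-dimensional centered waves that reach a vacuum opening between two gas states. To our knowledge, all existence results for centered waves of \eqref{euler} without symmetry or self-similarity concern a bounded time interval. We claim no novelty for short-time existence as such. Section \ref{S:local} contains a proof because we need a version that is uniform as $\e\to0$.

Global results on centered waves in spherical symmetry are due to Zhang \cite{Zh}. Without symmetry, Wang \cite{Wang} constructed global irrotational exterior solutions from classical data, and Ginsberg and Rodnianski \cite{GR} treated irrotational shocks.

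For expanding gases, Serre \cite{Se} and Grassin \cite{Gr} proved global existence when the sound speed is small in a high Sobolev space on $\R^d$. For the physical vacuum, where $c^2$ vanishes like the distance to the boundary, Had\v zi\'c and Jang \cite{HJ} and Shkoller and Sideris \cite{SS} proved global existence near affine motions. In all these works the density is continuous, and no pinching is required.

\subsection{An application to the Riemann problem}

\begin{corollary}
Let $\Omega_-\Subset\Omega$ be smooth and open, with outer normal $n$, and let $\Omega_+=\Omega\setminus\overline{\Omega}_-$. On $\Omega_\pm$ prescribe density $\e^{1/a}\mathring\rho_\pm$, velocity $x+\e\mathring v_\pm$ and entropy $\mathring s_\pm$, smooth up to the boundary, with $\mathring\rho_\pm>0$. Suppose that
\[
(\mathring v_+-\mathring v_-)\cdot n>\tfrac2{\gamma-1}(\mathring c_++\mathring c_-)\quad\text{on }\p\Omega_-.
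\]
For small $\e$ there is a global admissible solution in which this jump is resolved by two centered waves separated by vacuum.
\end{corollary}

\begin{proof}
Apply Theorem \ref{rough} to each body. In the variable $x/(1+t)$, the two fronts issuing from $\p\Omega_-$ are $y+\frac{\e t}{1+t}(\mathring v_\pm\mp a^{-1}\mathring c_\pm n)$. For small $\e$ and all $t>0$ they are strictly ordered graphs over $\p\Omega_-$. Hence the two densities have disjoint supports, and the solutions can be superposed.
\end{proof}

\subsection{The ideas of the proof}

The gradient of \eqref{plane} does not depend on $c_0$. So the wave is never a small Lipschitz perturbation, and the argument of \cite{Se,Gr} does not apply to it. Instead, as $\e\to0$ the wave becomes a thin layer, governed at each point of $\Gamma$ by a one dimensional problem with large data. After a normalization, the gradients of its two Riemann invariants satisfy
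\[
L_\pm P_\pm=HP_\pm\Big(1-\frac{1+a}2P_\pm-\frac{1-a}2P_\mp\Big)+K(P_\mp-P_\pm),\qquad H>0.
\]
This is a Lotka--Volterra system along characteristics. Hypothesis (H3) makes $K$ positive, and then $P_\pm\to1$. Sign conditions on such gradients are a familiar tool for symmetric flows; see for instance \cite{CEH}.

A second difficulty appears at $t=\infty$. The sound speed decays, and each transversal derivative on $C_0$ costs a factor $c^{-1}$. We compute the resulting growth rates for all jets and absorb them in a time-dependent weight, which also handles the vacuum. The weighted energy obeys an inequality that is integrable in time. This carries global existence from $\e=0$ to small $\e$.

\section{The geometry of the wave and the precise statement of the results}\label{S:geo}

We assume (H1) and (H2) throughout. Hypothesis (H3) enters only through Section \ref{S:limit}. We use the constants
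\[
m=da,\quad \alpha=\tfrac{1+a}2,\quad\alpha'=\tfrac{1-a}2,\quad\beta=\tfrac{1+m}2,\quad\kappa=\tfrac a{1+a},\quad\mu=\tfrac12\min\{1,m\},\quad\theta_*=\min\{\tfrac12,\tfrac{1-a}{2a}\}.
\]
The parameters $(\e,\eta)$ range over $[0,\e_0]^2$, where $\e_0$ will be decreased finitely many times. With $\tau=\log(1+t)$, we write $F=\cO(e^{k\tau})$ if $F$ and each of its derivatives in $\tau$ and in space is $O(e^{k\tau})$, uniformly in the parameters.

\subsection{The comoving variables}

Extend $\mathring v$ with compact support. For small $\eta$ the field $v_0$ satisfies (H1), so $x=\xi+tv_0(\xi)$ is a diffeomorphism of $\R^d$ for each $t\ge0$. As in \cite{MUK,Se,Gr}, we subtract the free flow and symmetrize:
\[
v=v_0(\xi)+\e w,\qquad c=\e ab\sigma,\qquad b=e^{s/(2\gamma)}.
\]
Then $\rho^{-1}\nabla_xp=\e^2ab^2\sigma\nabla_x\sigma$. With $\nabla v_0=(\p_jv_0^i)$, put
\[
\Theta=\big(e^{-\tau}I+(1-e^{-\tau})\nabla v_0\big)^{-T},\qquad M=(\nabla v_0)\Theta^T .
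\]
We have $\nabla_x=e^{-\tau}\Theta\nabla_\xi$ and
\begin{equation}\label{theta}
\Theta^{\pm1}=\cO(1),\qquad M=I+\cO(e^{-\tau}),\qquad\p_\tau\Theta=(I-M^T)\Theta,\qquad\p_\tau M=M-M^2.
\end{equation}
For $U=(\sigma,w,s)$, the equations \eqref{euler} become
\begin{equation}\label{sys}
\p_\tau U+\e A(U,\Theta\nabla)U+\cD U=0,\qquad\cD=\diag(a\tr M,M,0).
\end{equation}
Here $A$ is linear in its second argument:
\[
A(U,\nu)=(w\cdot\nu)I+a\sigma J(s,\nu),\qquad J(s,\nu)V=(\nu\cdot V_w,\;b^2V_\sigma\nu,\;0)
\]
for $V=(V_\sigma,V_w,V_s)$. The matrix $S=\diag(b^2,I,1)$ symmetrizes $A$. We write $U'=(\sigma,w)$. Note that $A$ is linear in $U'$ and block diagonal with respect to $(U',s)$. Hence, for $0<\delta\le\mu$, the function $\widetilde U=(e^{\delta\tau}U',s)$ satisfies
\begin{equation}\label{tilde}
\p_\tau\widetilde U+\e e^{-\delta\tau}A(\widetilde U,\Theta\nabla)\widetilde U+\cD_\delta\widetilde U=\cO(e^{-\tau})\widetilde U,
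\end{equation}
where $\cD_\delta=\diag(m-\delta,(1-\delta)I,0)$ and $S\cD_\delta\ge0$.

\subsection{The sound cone and the vacuum front}

Let $\mathring b=e^{\mathring s/(2\gamma)}$ and $\mathring\sigma=\mathring c/(a\mathring b)$. We use two solutions of \eqref{sys} with data in $C_c^\infty(\R^d)$. The data of the interior solution $U^i$ extend $(\mathring\sigma,0,\mathring s)$ from $\overline\Omega$. The data of the exterior solution $U^e$ have $\sigma\equiv0$ and equal $(0,\bs n,\mathring s)$ on $\Gamma$.

\begin{lemma}\label{L:smooth}
Both solutions are global and smooth in $(\e,\eta,\tau,\xi)$. They satisfy $U'=\cO(e^{-\mu\tau})$, $s=\cO(1)$ and $\p_\tau s=\cO(e^{-\mu\tau})$. Moreover $\sigma^e\equiv0$, and $\log(e^{m\tau}\sigma^i)=\cO(1)$ near $\overline\Omega$.
\end{lemma}

\begin{proof}
For \eqref{tilde} with $\delta=\mu$, the standard $H^k$ energy $E_k$ obeys
\[
\dot E_k\le\big(\e e^{-\mu\tau}C_k(\|\widetilde U\|_{C^1})+C_ke^{-\tau}\big)E_k.
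\]
For small $\e$ this bounds $E_k$ for one $k>\frac d2+1$, and then for all $k$. The equation bounds the time derivatives. The last claim follows from
$(\p_\tau+\e w\cdot\Theta\nabla)(e^{m\tau}\sigma)=\cO(e^{-\mu\tau})e^{m\tau}\sigma$, because the flow of this vector field is $O(\e)$-close to the identity in each $C^k$.
\end{proof}

Near $\Gamma$ we write $\xi=y+\e r\,n(y)$, with $y\in\Gamma$ and $r$ in a large fixed interval. Then
\[
\e\Theta\nabla=\Theta n\,\p_r+\e\ns,\qquad\ns=\Theta(I+\e r\,dn)^{-1}\nabla_\Gamma .
\]
In the variables $(\tau,r,y)$, the system \eqref{sys} keeps its normal derivatives at $\e=0$. The vacuum front $\cV=\{r=f\}$ and the cone $C_0=\{r=h\}$ are defined by $f=h=0$ at $\tau=0$ and
\begin{equation}\label{HJ}
\p_\tau f=w^e\cdot(\Theta n-\e\ns f),\qquad
\p_\tau h=w^i\cdot(\Theta n-\e\ns h)-ab^i\sigma^i|\Theta n-\e\ns h| .
\end{equation}
The right sides are $\cO(e^{-\mu\tau})$, and they involve the unknown and its gradient only after multiplication by $\e$. So their characteristics move in $\Gamma$ by $O(\e)$ in each $C^k$. For small $\e$ we obtain global solutions, smooth in the parameters, with $\p_\tau f,\p_\tau h=\cO(e^{-\mu\tau})$. Since $\sigma^e=0$, the particles of $U^e$ move on straight lines. Thus $\cV$ is the front described in Theorem \ref{rough}.

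Let $\ell=f-h$. At $\e=\eta=0$ we have $w^i=0$ and, by (H2), $w^e=e^{-\tau}\bs\,\Theta n$ on $\Gamma$. Hence $\p_\tau\ell>0$ in that case. By continuity in the parameters and the decay of $\p_\tau\ell$,
\[
\ell\approx\min\{\tau,1\},\qquad\ell_0:=\p_\tau\ell|_{\tau=0}=(1+a)\bs
\]
for all small $(\e,\eta)$.

\subsection{The coordinate system in the wave}

We parametrize $\{h\le r\le f\}$ by $r=X(\tau,z,y):=f-z\ell$. Thus $z=0$ is $\cV$ and $z=1$ is $C_0$. In the variables $(\tau,z,y)$, and with $\nu=\Theta n-\e\ns X$, we have
\begin{equation}\label{grad}
\e\Theta\nabla=-\ell^{-1}\nu\,\p_z+\e\ns,
\end{equation}
and \eqref{sys} reads
\begin{equation}\label{zsys}
\p_\tau U-\cN\p_zU+\e A(U,\ns)U+\cD U=0,\qquad\cN=\ell^{-1}\big(A(U,\nu)-\p_\tau X\big).
\end{equation}
We seek $U=U^e+zW$. By \eqref{HJ}, $\ell\cN$ vanishes at $z=0$ for every $W$. So $\mathcal M=\ell\cN/z$ is a smooth function of $(\e,\eta,\tau,z,y,W)$ up to $z=0$ and $\tau=0$. Subtracting the equation for $U^e$ and multiplying by $\tau/z$, we get
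\begin{equation}\label{Wsys}
\mathcal E(W):=\tau\p_\tau W-\frac\tau\ell\mathcal M\,(z\p_z+1)W+\tau\e A(U,\ns)W+\tau\mathcal K=0,
\end{equation}
where $\mathcal K=\cD W+\e z^{-1}\big(A(U,\Theta\nabla)-A(U^e,\Theta\nabla)\big)U^e$ is a smooth function of the same variables.

Fix finitely many smooth vector fields $Z$ that span $T\Gamma$, and write $Z^I$ for their products. A smooth function $W$ on $[0,T]\times(0,1]\times\Gamma$ is \emph{regular} if
\begin{itemize}
\item $W$ and all its derivatives with respect to $\p_\tau$, $z\p_z$ and $Z$ are bounded;
\item those derivatives that contain at least one $z\p_z$ are $O(z^\theta)$ for every $\theta<\theta_*$.
\end{itemize}
Smooth functions of $z$ and of regular functions are regular. If $W$ is regular, then $Z^IU$ and $\p_zZ^IU$ are bounded, and
\begin{equation}\label{vac}
|\p_z^kZ^IU|\lesssim z^{1+\theta-k}\qquad(k\ge2,\ \theta<\theta_*).
\end{equation}
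A \emph{fan} on $[0,T]$ is a regular solution of \eqref{Wsys} with
\[
U=U^i\ \text{ at }z=1,\qquad W=W_0:=(\mathring\sigma,-\bs n,0)\ \text{ at }\tau=0.
\]
The second condition says that the wave starts as \eqref{plane} at each point of $\Gamma$. A fan on $[0,\infty)$ is a fan on every $[0,T]$.

\subsection{The precise statements}

We call $(\rho,v,s)$ an \emph{admissible solution} on $[0,T]\times\R^d$ if it is bounded on compact sets, $\rho\ge0$ has compact support, and the following hold, with the initial data included in the weak formulations:
\begin{itemize}
\item mass and momentum are conserved in the sense of distributions;
\item $\p_t(\rho\chi(s))+\dv(\rho\chi(s)v)\ge0$ for every nondecreasing concave $\chi:\R\to\R$;
\item $\int(\frac12\rho|v|^2+\frac p{\gamma-1})\,dx$ is at most its initial value for almost every $t$.
\end{itemize}
This class includes the bounded, compactly supported weak solutions of the isentropic system that satisfy the energy inequality.

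\begin{theorem}\label{main}
Assume (H1)--(H3). There are $\e_0,\delta,C>0$ such that a fan exists on $[0,\infty)$ whenever $0<\e\le\e_0$ and $0\le\eta\le\e_0$. Extend $U$ by $U^i$ inside $C_0$ and by $U^e$ outside $\cV$. Then:
\begin{itemize}
\item[1)] $(\rho,v,s)$ is an admissible solution with data \eqref{data}. For $t>0$, $(c,v,s)$ is locally Lipschitz, and it is smooth off $C_0\cup\cV$. The density is positive exactly inside $\cV$.
\item[2)] For all $t>0$,
\begin{equation}\label{decay}
\Big|\nabla v-\frac I{1+t}\Big|+|\nabla c|\le\frac C{t(1+t)^\delta}.
\end{equation}
The jump of $\nabla v$ across $C_0$ is comparable to $t^{-1}(1+t)^{-\beta}$.
\item[3)] $t^d\rho(t,t\,\cdot)$ converges uniformly to a continuous function, which is positive exactly in the region bounded by $(v_0+a^{-1}c_0n)(\Gamma)$.
\item[4)] Every admissible solution with data \eqref{data} has the same $(\rho,\rho v,\rho s)$.
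\end{itemize}
\end{theorem}

\begin{theorem}\label{blow}
Let $\Omega$ be the unit ball, $\mathring\rho=1$, $\mathring s=0$, $\eta=0$ and $v_*=(x^1,\lambda x^2,\dots,\lambda x^d)$. If $\lambda>0$ is small in terms of $(d,\gamma)$, and $\e>0$ is small in terms of $\lambda$, then a fan exists for a short time, but there is no fan on $[0,\infty)$.
\end{theorem}

\section{Determine the jets on the whole cone}\label{S:jets}

As in \cite{WYY}, the transversal derivatives on $C_0$ solve a hierarchy of transport equations. We need the solution that is singular at $\tau=0$, and its size as $\tau\to\infty$. Put $q=r-h=(1-z)\ell$.

\begin{lemma}\label{L:jets}
There is a formal solution $U^i+\sum_{k\ge1}q^kY_k(\tau,y)$ of \eqref{sys} with the following properties.
\begin{itemize}
\item[1)] $\tau Y_1$ and $\tau^{k-1}Y_k$, $k\ge2$, are smooth in $(\e,\eta,\tau,y)$ for all $\tau\ge0$, and $\ell Y_1=-W_0$ at $\tau=0$.
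\item[2)] Away from $\tau=0$ we have $|Y_1|\approx e^{-\beta\tau}$ and
\begin{equation}\label{jets}
Y_k=\cO\big(e^{(m(k-1)-\beta)\tau}\big).
\end{equation}
\item[3)] $Y_1$ is a positive multiple of $\br=\frac12(-1/b,\hat\nu,0)$, where $\hat\nu=\nu/|\nu|$ and $b$ are evaluated on $C_0$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The hierarchy.} In the variables $(\tau,q,y)$, the coefficient of $\p_qU$ in \eqref{sys} is
\[
\cA(q,U)=A(U,\Theta n-\e\ns h)-\p_\tau h.
\]
At $q=0$ and $U=U^i$, let $\cA_0$ be its value, $\cA'$ its differential in $U$, and $\cA_1$ the total derivative of $\cA(q,U^i)$ in $q$. Also at $q=0$, put
\[
\cT Y=\p_\tau Y+\e A(U^i,\ns)Y+\cD Y+\e\big(d_UA(U^i,\Theta\nabla)\cdot Y\big)U^i.
\]
The coefficients of $q^0$, $q^1$ and $q^k$, $k\ge2$, give $\cA_0Y_1=0$ and
\begin{align}
2\cA_0Y_2+(\cT+\cA_1)Y_1+\cA'(Y_1)Y_1&=0,\label{h1}\\
(k+1)\cA_0Y_{k+1}+(\cT+k\cA_1)Y_k+k\cA'(Y_1)Y_k+\cA'(Y_k)Y_1&=F_k.\label{hk}
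\end{align}
Here $F_k$ is a sum of monomials in $Y_j$ and $ZY_j$, $j<k$, with $\cO(1)$ coefficients. The indices $j$ in each monomial add up to at most $k+1$. The monomials with $k+1$ factors form a multiple of $d_U^k\cA(Y_1,\dots,Y_1)Y_1$.

By \eqref{HJ}, $\cA_0=ab\sigma^i|\nu|\,(I+b^{-1}J(s,\hat\nu))$, and the last factor has eigenvalues $0,1,2$. Its right and left kernels are spanned by $\br$ and $\bl=(-b,\hat\nu,0)$, with $\bl\br=1$. By Lemma \ref{L:smooth}, $\cA_0=\cO(e^{-m\tau})$, and its inverse on $\ker\bl$ is $\cO(e^{m\tau})$. A direct computation gives
\[
\cA'(\br)\br=\alpha|\nu|\br,\qquad\bl(\cT+k\cA_1)(\psi\br)=L\psi+g_k\psi,
\]
where $L=\p_\tau+\e(w^i-ab\sigma^i\hat\nu)\cdot\ns$ generates $C_0$, and
\[
g_k=\bl\cD\br+\cO(e^{-\mu\tau})=\beta+\cO(e^{-\mu\tau}).
\]
The term of $\cT$ that contains $\nabla s^i$ does not decay, but $\bl$ annihilates it. Since $L=\p_\tau+\cO(e^{-\mu\tau})\cdot\nabla_\Gamma$, its flow and the inverse flow are $\cO(1)$. We may therefore integrate along $L$ as if $L=\p_\tau$.

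\emph{The first jet.} Put $Y_1=\psi_1\br$. Applying $\bl$ to \eqref{h1} gives the Riccati equation $L\psi_1+g_1\psi_1+\alpha|\nu|\psi_1^2=0$. We take $\psi_1=1/u$, where
\[
Lu=g_1u+\alpha|\nu|,\qquad u|_{\tau=0}=0.
\]
Then $u>0$ for all $\tau>0$, $u=\alpha\tau+O(\tau^2)$, and $\log(e^{-\beta\tau}u)=\cO(1)$ away from $\tau=0$. This proves the claims on $Y_1$. It also shows that $\alpha|\nu|\psi_1-1/\tau$ is smooth.

\emph{The higher jets.} For $k\ge2$ write $Y_k=\psi_k\br+Y_k^\sharp$ with $\bl Y_k^\sharp=0$. The equation of order $k-1$ determines $Y_k^\sharp$. Applying $\bl$ to \eqref{hk} gives
\begin{equation}\label{pk}
L\psi_k+\big(g_k+(k+1)\alpha|\nu|\psi_1\big)\psi_k=G_k,
\end{equation}
where $G_k$ is a linear combination of $F_k$, $\cT Y_k^\sharp$, $Y_k^\sharp$ and $\psi_1Y_k^\sharp$ with $\cO(1)$ coefficients.

We prove 1) by induction. The terms of order $\tau^{-2}$ in \eqref{h1} cancel, so $\tau Y_2^\sharp$ is smooth. Suppose that 1) holds below order $k$ and that $\tau^{k-1}Y_k^\sharp$ is smooth. Since $\cA$ is affine in $U'$ and $Y_1$ has no entropy component, $d_U^k\cA(Y_1,\dots,Y_1)=0$. Hence $\tau^kF_k$ and $\tau^kG_k$ are smooth. For $\Psi=\tau^{k-1}\psi_k$, equation \eqref{pk} becomes $\tau L\Psi+(2+\tau g)\Psi=\tau^kG_k$ with $g$ smooth. It has the smooth solution
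\[
\Psi(\tau)=e^{-\int_0^\tau g}\int_0^1\vartheta\,e^{\int_0^{\vartheta\tau}g}\,(\vartheta\tau)^kG_k(\vartheta\tau)\,d\vartheta .
\]
Then \eqref{hk} shows that $\tau^kY_{k+1}^\sharp$ is smooth.

The same induction proves \eqref{jets}. By \eqref{h1} the bound holds for $Y_2^\sharp$. A monomial of $F_k$ with $j\ge2$ factors has exponent at most $m(k+1-j)-j\beta\le m(k-1)-\beta$, and the linear ones are also within this bound. So $G_k$ obeys \eqref{jets}. The coefficient in \eqref{pk} is $\beta+\cO(e^{-\mu\tau})$ and $m(k-1)>0$, so $\psi_k$ obeys \eqref{jets} too. Inverting $\cA_0$ in \eqref{hk} costs a factor $e^{m\tau}$, which gives the bound for $Y_{k+1}^\sharp$.
\end{proof}

\section{Construct the wave near the initial singularity}\label{S:local}

\begin{proposition}\label{P:local}
There is $\tau_0>0$ such that a fan exists on $[0,\tau_0]$ for all $(\e,\eta)\in[0,\e_0]^2$. It has the following properties.
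\begin{itemize}
\item[1)] It continues as a fan for as long as $W$, $z\p_zW$ and $ZW$ stay bounded.
\item[2)] Its Taylor series at $z=1$ is that of Lemma \ref{L:jets}. Every particle path in $\{z>0\}$, followed backwards, reaches $C_0$ at a positive time. In particular $\sigma>0$ for $z>0$.
\item[3)] If the fan with $\e=\eta=0$ exists on $[0,T]$, so do the fans with small $(\e,\eta)$. They are regular uniformly in the parameters, and they converge to it with all derivatives in $\p_\tau,z\p_z,Z$ as $(\e,\eta)\to0$.
\end{itemize}
\end{proposition}

We follow Alinhac \cite{Al} in correcting an approximate solution of high order, and Rendall \cite{Re} in reducing the characteristic problem to a Cauchy problem.

\subsection{The approximate solution}

By Lemma \ref{L:jets} and Borel's lemma, there is a function $W^{(0)}$, smooth for $\tau\ge0$ and $0\le z\le1$, such that $W^{(0)}=W_0$ at $\tau=0$ and $U^e+zW^{(0)}$ has the prescribed Taylor series at $z=1$. So $\mathcal E(W^{(0)})$ is flat at $z=1$, that is, it vanishes there to infinite order. At $\tau=0$,
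\[
\mathcal M=(W_w\cdot n+\ell_0)I+aW_\sigma J(\mathring s+zW_s,n).
\]
For $W=W_0$ this is $\kappa\ell_0(I+J/\mathring b)$, which annihilates $W_0$. Hence $\mathcal E(W^{(0)})=0$ at $\tau=0$.

Adding $\tau^kV(z,y)$, $k\ge1$, to an approximate solution changes $\mathcal E$ by $\tau^k\mathcal L_kV+O(\tau^{k+1})$. Let $V_\pm=V_w\cdot n\pm\mathring bV_\sigma$, and let $V_0$ consist of $V_s$ and the tangential part of $V_w$. The formula for $\mathcal M$ gives
\begin{align*}
(\mathcal L_kV)_0&=\big(k-\kappa(z\p_z+1)\big)V_0,\\
(\mathcal L_kV)_+&=\big(k-2\kappa(z\p_z+1)\big)V_+-\gamma^{-1}\kappa\bs\,zV_s,\\
(\mathcal L_kV)_-&=(k+1)V_-+(\alpha'/\alpha)V_+-\gamma^{-1}\kappa\bs\,zV_s .
\end{align*}
This system is triangular. For $j=1,2$, the equation $(k-j\kappa(z\p_z+1))u=F$ is solved by
\[
u(z)=\frac1{j\kappa}\int_z^1\Big(\frac z{z'}\Big)^{\frac k{j\kappa}-1}F(z')\frac{dz'}{z'},\qquad\frac k{j\kappa}-1\ge\frac{1-a}{2a}\ge\theta_* .
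\]
If $F$ is regular and flat at $z=1$, so is $u$, because the formula then commutes with $z\p_z$ and $Z$. We can thus remove the Taylor coefficients of $\mathcal E$ at $\tau=0$ one at a time.

Borel summation in $\tau$ now gives a function $W^a$, regular on every $[0,T]$ together with its derivatives in the parameters. The difference $W^a-W^{(0)}$ is flat at $z=1$, and $\mathcal E(W^a)$ is flat both at $z=1$ and at $\tau=0$.

\subsection{The correction}

Put $W=W^a+V$ and $\zeta=-\log z$. After multiplication by $S$, \eqref{Wsys} becomes
\begin{equation}\label{Vsys}
Q^0\tau\p_\tau V+Q^1\p_\zeta V+Q^2\cdot\nabla_\Gamma V+Q^3V=F .
\end{equation}
The matrices depend on $(\e,\eta,\tau,\zeta,y,V)$ and are bounded with all derivatives for bounded $\tau$ and $V$. The first three are symmetric, and $Q^0$ is uniformly positive. The source $F$ is independent of $V$, regular, and flat at $\tau=0$ and at $\zeta=0$. At $\zeta=0$, $V=0$ we have $Q^1=\frac\tau\ell S\cA_0\ge0$. We extend the matrices to $\zeta\in\R$, keeping these properties, and we extend $F$ by zero.

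Let $\chi_j=1/\cosh(\zeta-j)$ and $|V|_k=\sup_{j\in\mathbb Z}\|\chi_jV\|_{H^k(\R\times\Gamma)}$. We use the standard theory of symmetric hyperbolic systems in these uniformly local norms \cite{Kato,Majda}. Data with all $|V|_k$ finite at a time $\tau_1>0$ launch a unique solution in the same class, which continues while its $C^1$ norm is bounded. The energy and Moser inequalities give
\begin{equation}\label{ul}
|V(\tau)|_k\le C_k|V(\tau_1)|_k+C_k\int_{\tau_1}^\tau\big(|V|_k+|F|_k\big)\frac{d\tau'}{\tau'},
\end{equation}
where $C_k$ depends on the $C^1$ norm and on an upper bound for $\tau$, but not on $\tau_1$.

Solve \eqref{Vsys} with $V(\tau_1)=0$. While $\|V\|_{C^1}\le1$, Gronwall's inequality gives
\[
|V(\tau)|_k\le C_k\int_0^\tau\Big(\frac\tau{\tau'}\Big)^{C_k}|F(\tau')|_k\frac{d\tau'}{\tau'}\le C_{k,l}\,\tau^l\qquad\text{for all }k,l .
\]
So the solution exists up to a time $\tau_0$ independent of $\tau_1$ and of the parameters.

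Moreover $V=0$ for $\zeta\le0$, for as long as $V$ exists. To see this, treat $(Q^1(V)-Q^1(0))\p_\zeta V$ as a term of order zero, and use the $\chi_0$-weighted $L^2$ estimate on $\{\zeta\le0\}$. The boundary term has the favorable sign.

Letting $\tau_1\to0$ along a subsequence, we obtain a smooth solution $V$ that vanishes for $\zeta\le0$ and is $O(\tau^l)$ with all derivatives, for every $l$.

It remains to check the decay in $\zeta$. The function $\p_\zeta V$ solves a linear system of the form \eqref{Vsys}. Its source consists of $\p_\zeta F$ and of the explicit $\zeta$-derivatives of the matrices, multiplied by $V$ or its first derivatives. This source is supported in $\zeta\ge0$ and is $O(\tau^le^{-\theta\zeta})$ for all $l$ and all $\theta<\theta_*$. The $L^2$ estimate with the single weight $\chi_j$ gives $\|\chi_j\p_\zeta V\|_{L^2}\lesssim e^{-\theta j}$ for $j\ge0$. Interpolating with the bounds on higher derivatives, we find that $V$ is regular. This argument applies on every compact interval of existence. We have proved existence, 1), and the first claim of 2).

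Along a particle path, $d\zeta/d\tau=(w\cdot\nu-\p_\tau X)/(z\ell)=\kappa/\tau+O(1)$. So the path reaches $\zeta=0$ at a positive time. Along it $\sigma$ solves a linear homogeneous equation, which completes 2).

For 3), let $V_*$ be the correction for $\e=\eta=0$. While $\|V-V_*\|_{C^1}\le1$, all the above bounds are uniform. The difference $V-V_*$ is flat at $\tau=0$ and solves a linear system of the form \eqref{Vsys} with source $O((\e+\eta)\tau^l)$. Hence $|V-V_*|_0\lesssim\e+\eta$. By interpolation, the difference tends to zero with all derivatives. This improves the $C^1$ bound and proves 3).\qed

\section{The limiting one dimensional problem}\label{S:limit}

From now on we fix
\[
N=2d+3,\qquad\delta=\min\Big\{a,\frac1{4N}\Big\}\le\mu,\qquad\theta=\frac{\theta_*}3,\qquad
\varphi=z\big(1-z+e^{-(m-\delta)\tau}\big).
\]
The weight satisfies $z(1-z)\le\varphi\le1$, $|\p_z\varphi|\le2$ and $\p_\tau\varphi\le0$. Treating $z\le\frac12$ and $z\ge\frac12$ separately, we see that
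\begin{equation}\label{hardy}
F(0)=0\quad\Longrightarrow\quad\frac{|F|}\varphi\lesssim\sup_z|\p_zF|+e^{(m-\delta)\tau}|F(1)| .
\end{equation}
We shall apply this to $Z^I\cN$. For any fan and $\tau\ge\tau_0$,
\begin{equation}\label{Nbdry}
\cN|_{z=0}=0,\qquad\cN|_{z=1}=\ell^{-1}\cA_0=\cO(e^{-m\tau}).
\end{equation}

\begin{proposition}\label{P:limit}
Assume (H3). For $\e=\eta=0$ the fan is global and $s=\mathring s(y)$. For $\tau\ge\tau_0$,
\begin{equation}\label{point}
\varphi^{(k-1-2\theta)_+}|\p_z^kZ^IU'|\le Ce^{-\delta\tau},\qquad k+|I|\le N .
\end{equation}
\end{proposition}

We prove \eqref{point} on the interval of existence, with $C$ independent of that interval. Since $W=(U-U^e)/z$, Proposition \ref{P:local}, 1) then gives global existence. We are free to decrease $\tau_0$.

\subsection{Transport equations for the Riemann invariants}

Now $y$ is a parameter, $\nu=\Theta n$, and $\Theta,M$ are symmetric, commuting and independent of $r$. Along particle paths $s$ is constant. By \eqref{theta}, the derivative of $e^\tau\Theta^{-1}w$ along them is parallel to $n$. These paths start on $C_0$, where $s=\mathring s(y)$ and $w=0$. Hence $s=\mathring s(y)$ and $w=u\hat\nu$ for a scalar $u$.

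Put $M_\nu=\hat\nu\cdot M\hat\nu$. The Riemann invariants $R_\pm=u\pm\mathring b\sigma$ satisfy
\begin{equation}\label{RI}
L_\pm R_\pm=-\beta_1R_\pm-\beta_2R_\mp,\qquad L_\pm=\p_\tau+|\nu|(\alpha R_\pm+\alpha'R_\mp)\p_r,
\end{equation}
where $\beta_1=\frac12(M_\nu+a\tr M)$ and $\beta_2=\frac12(M_\nu-a\tr M)$. The field $L_-$ is tangent to $C_0$, and $L_+$ enters the wave there. No integral curve in $\{z>0\}$ meets $z=0$ at a finite positive time. Define
\[
H=(\hat\nu\cdot M^{-1}\hat\nu)^{-1}=1+O(e^{-\tau}),\qquad P_\pm=1+\frac{|\nu|}H\p_rR_\pm .
\]
By \eqref{theta}, $\p_\tau\log|\nu|=1-M_\nu$ and $\p_\tau\log(\nu\cdot M^{-1}\nu)=1-H$. Thus $\p_\tau\log(|\nu|/H)=M_\nu-H$. Differentiating \eqref{RI} in $r$, we obtain
\begin{equation}\label{LV}
L_\pm P_\pm=\Phi(P_\pm,P_\mp),\qquad\Phi(P,Q)=HP(1-\alpha P-\alpha'Q)+K(Q-P),
\end{equation}
where $2K=(1-a)H+a\tr M-M_\nu$.

\begin{lemma}
Under (H3), $K>0$ for all $\tau\ge0$.
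\end{lemma}

\begin{proof}
Let $\lambda\le\Lambda$ be the extreme eigenvalues of $M$. An eigenvalue $\lambda_j$ of $\nabla v_*$ gives the eigenvalue $(1+t)\lambda_j/(1+t\lambda_j)$ of $M$. So $\Lambda/\lambda$ does not increase, and it satisfies (H3) at all times. From $M+\lambda\Lambda M^{-1}\le(\lambda+\Lambda)I$ we get
\[
M_\nu-H\le\lambda+\Lambda-\frac{\lambda\Lambda}H-H\le(\sqrt\Lambda-\sqrt\lambda)^2 .
\]
Also $\tr M\ge M_\nu+(d-1)\lambda$. Therefore $2K\ge(d-1)a\lambda-(1-a)(\sqrt\Lambda-\sqrt\lambda)^2>0$.
\end{proof}

\subsection{Decay of the first derivatives}

At $\tau=0$ we have $R_+=\bs$ and $R_-=(1-2z)\bs$. By regularity, $P_+=O(1)$ and $P_-=(\alpha H\tau)^{-1}+O(1)$. We may thus assume that $P_-\ge1$ on $(0,\tau_0]$.

On $C_0$ we have $P_+=1$ at all times, by Lemma \ref{L:jets}, 3) and $\p_rU^i=0$. Along $L_+$ we have $d\zeta/d\tau=2\kappa/\tau+O(1)$, so every integral curve of $L_+$ starts on $C_0$ at a positive time. Along it, \eqref{LV} can be read as a linear equation for $P_+$ with the positive source $KP_-$. Hence $P_+>0$ on $(0,\tau_0]$. Integrating again over $[\tau_0/2,\tau_0]$, where the coefficients are bounded, gives $\inf P_+(\tau_0)>0$.

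Choose constants $0<\underline P(\tau_0)\le1\le\overline P(\tau_0)$ that enclose the values of $P_\pm(\tau_0)$. Continue them by
\[
\p_\tau\underline P=H\underline P(1-\alpha\underline P-\alpha'\overline P),\qquad
\p_\tau\overline P=H\overline P(1-\alpha\overline P-\alpha'\underline P).
\]
Since $\alpha+\alpha'=1$, the inequalities $0<\underline P\le1\le\overline P$ persist. Since $\alpha-\alpha'=a$,
\[
\p_\tau\big(\overline P/\underline P-1\big)=-aH\overline P\,\big(\overline P/\underline P-1\big).
\]
So these functions are global, and $\overline P-\underline P\le\overline P/\underline P-1\lesssim e^{-a\tau}$.

For $Q\in[\underline P,\overline P]$, the signs of $K$ and $\alpha'$ give $\Phi(\overline P,Q)\le\p_\tau\overline P$ and $\Phi(\underline P,Q)\ge\p_\tau\underline P$. Let $D(\tau)$ be the supremum of the distances from $P_\pm$ to $[\underline P,\overline P]$. The boundary value $P_+=1$ lies in this interval, and $\Phi$ is locally Lipschitz. Integration along characteristics therefore gives $D(\tau)\le C\int_{\tau_0}^\tau D$ on compact intervals. Thus $D=0$. Using also $U=U^e$ at $z=0$, we conclude that
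\begin{equation}\label{first}
|R_\pm|+|\p_zR_\pm|\lesssim e^{-a\tau}.
\end{equation}

\subsection{Decay of the higher derivatives}

In the variables $(\tau,z)$ we have $L_\pm=\p_\tau-\cN_\pm\p_z$, where
\[
\cN_\pm=\ell^{-1}\big(|\nu|(\alpha R_\pm+\alpha'R_\mp)-\p_\tau X\big).
\]
These functions satisfy \eqref{Nbdry}. By \eqref{hardy} and \eqref{first}, $|\p_z\cN_\pm|+|\cN_\pm|/\varphi\lesssim e^{-\delta\tau}$.

Let $\varpi_k=\varphi^{(k-1-2\theta)_+}$. We prove \eqref{point} by induction on $|I|$ and, for fixed $|I|$, on $k$. The cases $I=\emptyset$, $k\le1$ are \eqref{first}. Put $G_\pm=e^{\delta\tau}\varpi_k\p_z^kZ^IR_\pm$. Let $G^*(\tau)$ be the supremum of $|G_\pm|$ up to time $\tau$, over all $I$ of the given length. It is finite by \eqref{vac}.

Commuting \eqref{RI} with $\p_z^kZ^I$ produces the terms
\[
\big(\p_z^{k_1}Z^{I_1}\cN_\pm\big)\big(\p_z^{k+1-k_1}Z^{I_2}R_\pm\big),\qquad|I_1|+|I_2|=|I|,\quad k_1+|I_1|\ge1 .
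\]
If $k_1\ge1$ or $k=0$, we use $\varpi_k\le\varpi_{k_1}\varpi_{k+1-k_1}$. Otherwise we use $\varpi_k\le\varpi_{k+1}/\varphi$ and apply \eqref{hardy} to $Z^{I_1}\cN_\pm$. In each case one weighted factor is $O(e^{-\delta\tau})$ by induction, and the other is $O(e^{-\delta\tau}(1+G^*))$. Since $\beta_1=\beta+\cO(e^{-\tau})$ and $\beta_2=\frac{1-m}2+\cO(e^{-\tau})$, we obtain
\[
\Big|L_\pm G_\pm+\Big(\beta-\delta-\frac{\p_\tau\varpi_k}{\varpi_k}\Big)G_\pm\Big|\le\frac{|1-m|}2G^*+Ce^{-\delta\tau}(1+G^*).
\]
On $z=1$ the functions $G_\pm$ are bounded. This is clear for $k\le1$. For $k\ge2$, by \eqref{jets}, their exponential rate is at most
\[
\delta-(m-\delta)(k-1-2\theta)+m(k-1)-\beta\le N\delta+2\theta m-\beta<0 .
\]
Integrating along characteristics and using $\p_\tau\varpi_k\le0$, we find
\[
G^*(\tau)\le C+\frac{|1-m|}{2(\beta-\delta)}G^*(\tau)+C\int_{\tau_0}^\tau e^{-\delta\tau'}(1+G^*)\,d\tau' .
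\]
The middle coefficient is less than $1$, because $\delta<\min\{1,m\}$. Gronwall's inequality bounds $G^*$. This proves Proposition \ref{P:limit}.\qed

\section{Weighted energy estimates and global existence}\label{S:energy}

\subsection{The weighted norm}

Let $\omega_0=\omega_1=1$ and $\omega_k=\varphi^{k-\frac32-\theta}$ for $k\ge2$. Define
\[
\|F\|^2=\sum_{k+|I|\le N}\int_0^1\!\!\int_\Gamma\omega_k^2\,|\p_z^kZ^IF|^2\,dy\,dz .
\]

\begin{lemma}\label{L:calc}
Let $\mathfrak d=\p_z^kZ^I$ with $k+|I|\le N$. With constants independent of $\tau$,
\[
\|F\|_{C^1}\lesssim\|F\|,\qquad\|FG\|+\|\omega_k[\mathfrak d,FZ]G\|_{L^2}\lesssim\|F\|\,\|G\| .
\]
If $F=0$ at $z=0$, then also
\[
\|\omega_k[\mathfrak d,F\p_z]G\|_{L^2}\lesssim\|F\|_*\|G\|,\qquad\|F\|_*:=\|F\|+e^{(m-\delta)\tau}\|F|_{z=1}\|_{C^N(\Gamma)}.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{trace}
\sup_z\varphi^{(k-1)_+}\|\p_z^kZ^IF\|_{L^2(\Gamma)}\lesssim\|F\|\qquad(k+|I|\le N-1).
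\end{equation}
For $k\le1$ we integrate in $z$, using that $\omega_2^{-2}\le(z(1-z))^{2\theta-1}$ is integrable. For $k\ge2$, the function $\varphi^{2k-2}\|\p_z^kZ^IF\|^2_{L^2(\Gamma)}$ has $W^{1,1}(0,1)$ norm $\lesssim\|F\|^2$, because $\varphi^{2k-3}\le\omega_k^2$ and $\varphi^{2k-2}\le\omega_k\omega_{k+1}$. This proves \eqref{trace}. The $C^1$ bound follows from $H^d(\Gamma)\subset L^\infty(\Gamma)$.

Next consider a product $\omega_k(\p_z^{k_1}Z^{I_1}F)(\p_z^{k_2}Z^{I_2}G)$ whose orders $n_j=k_j+|I_j|$ satisfy $n_j\le N$ and $n_1+n_2\le N+1$. Assume that either $k_1+k_2=k$, or $k_1+k_2=k+1$ with $k_1,k_2\ge1$. If $\max k_j\ge2$, label the factors so that $k_1\le k_2$. Otherwise label them so that $n_1\le n_2$. In both cases
\[
n_1\le N-1,\qquad\omega_k\le\varphi^{(k_1-1)_+}\omega_{k_2}.
\]
We put the first factor in $L^\infty_z$ by \eqref{trace}, and the second in $L^2_z$. One of them has order at most $d+2$. We put that one in $L^\infty(\Gamma)$, which is possible since $2d+2=N-1$. So the product is $O(\|F\|\|G\|)$ in $L^2$.

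As $\omega_0=\omega_1$, the only terms not yet covered are
\[
\omega_k(Z^{I_1}F)\,\p_z^{k+1}Z^{I_2}G,\qquad k\ge1,\quad I_1\neq\emptyset,\quad|I_1|+|I_2|=|I|,
\]
in the last commutator. Suppose that $|I_1|\le N-2$. We use $\omega_k\le\omega_{k+1}/\varphi$ and bound $Z^{I_1}F/\varphi$ in $L^\infty_z$ by \eqref{hardy} and \eqref{trace}. One of the numbers $|I_1|+1$ and $k+1+|I_2|$ is at most $d+2$, so we conclude as before. If instead $|I_1|=N-1$, then $k=1$ and $I_2=\emptyset$. The Cauchy--Schwarz inequality from the nearer endpoint gives $\|Z^{I_1}F\|_{L^2(\Gamma)}\lesssim\varphi^{1/2}\|F\|_*$. Since $\varphi^{1/2}\le\omega_2$, it suffices to put $\omega_2\p_z^2G$ in $L^2_zL^\infty(\Gamma)$.
\end{proof}

\subsection{The energy inequality}

For a fan, put $\widetilde U=(e^{\delta\tau}U',s)$ and
\[
E(\tau)=\sum_{k+|I|\le N}\int_0^1\!\!\int_\Gamma\omega_k^2\;\p_z^kZ^I\widetilde U\cdot S\,\p_z^kZ^I\widetilde U\,dy\,dz .
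\]
This is finite by \eqref{vac}, used with exponent $2\theta$. The entropy is transported from $C_0$, so it stays in a fixed interval. Hence $E\approx\|\widetilde U\|^2$.

\begin{proposition}\label{P:energy}
There is an increasing function $\mathcal C$, independent of the parameters, such that $\dot E\le\mathcal C(E)e^{-\delta\tau}$ for $\tau\ge\tau_0$, as long as the fan exists.
\end{proposition}

\begin{proof}
Implicit constants may depend on an upper bound for $E$. By \eqref{tilde} and \eqref{zsys},
\[
\p_\tau\widetilde U-\cN\p_z\widetilde U+\e e^{-\delta\tau}A(\widetilde U,\ns)\widetilde U+\cD_\delta\widetilde U=\cO(e^{-\tau})\widetilde U,
\]
with $\cN=\ell^{-1}(e^{-\delta\tau}A(\widetilde U,\nu)-\p_\tau X)$. The algebra property bounds $\|e^{s/\gamma}\|$ through the exponential series. Together with \eqref{Nbdry} and \eqref{hardy}, it yields
\[
\|\cN\|_*+\sup|\cN|/\varphi+\sup|\p_\tau s|\lesssim e^{-\delta\tau}.
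\]

Apply $\mathfrak d=\p_z^kZ^I$, multiply by $2\omega_k^2S\mathfrak d\widetilde U$ and integrate. By Lemma \ref{L:calc}, the commutators and the right side contribute $O(e^{-\delta\tau})$. The terms with $S\cD_\delta$ and $\p_\tau\omega_k$ have the favorable sign. The other interior terms are $O(e^{-\delta\tau})$ after integration by parts, since $|\p_z\omega_k|\lesssim\omega_k/\varphi$.

There remain the boundary terms, which are bounded by $\omega_k^2|\cN||\mathfrak d\widetilde U|^2$. As $z\to0$ this is $O(z^{2\theta})$ at each time, so the vacuum contributes nothing. At $z=1$ we have $\p_z^kU=\p_z^kU^i+k!(-\ell)^kY_k$ for $k\ge1$. The terms with $k\le1$, and those coming from $U^i$, are $O(e^{-m\tau})$. For $k\ge2$ we use $\omega_k\le\varphi^{k-2}$ and \eqref{jets}. The exponential rate of the term coming from $Y_k$ is then at most
\[
-2(m-\delta)(k-2)-m+2\delta+2m(k-1)-2\beta=-1+2\delta(k-1)\le-\tfrac12 .
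\]
All boundary terms are therefore $O(e^{-\delta\tau})$.
\end{proof}

\subsection{Proof of Theorem \ref{main}, parts 1)--3)}

For $\e=\eta=0$, Proposition \ref{P:limit} gives
\[
E(\tau)\lesssim1+\int_0^1\varphi^{2\theta-1}dz,
\]
so $E\le E_*$ for some constant $E_*$ and all $\tau\ge\tau_0$. Choose $T\ge\tau_0$ with $\mathcal C(E_*+2)e^{-\delta T}<\delta$. By Proposition \ref{P:local}, 3), for small parameters the fan exists on $[0,T]$, with uniform bounds. By dominated convergence, $E(T)\le E_*+1$. Proposition \ref{P:energy} then keeps $E$ below $E_*+2$ at all later times of existence.

By \eqref{trace}, this bounds $U$, $\p_zU$ and $\p_zZU$, and hence $W$, $z\p_zW$ and $ZW$. So the fan is global.

The extended function $U$ is locally Lipschitz for $t>0$ and solves \eqref{sys} almost everywhere. The density $\rho=(\e a\sigma)^{1/a}e^{-s/\gamma}$ is locally Lipschitz, since $a<1$. Thus mass, momentum, energy and every $\rho\chi(s)$ are conserved in the sense of distributions. The solution is locally bounded and the wave has volume $O(t)$, so the data are attained. This proves 1).

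The bound \eqref{decay} follows from \eqref{theta}, \eqref{grad}, Lemma \ref{L:smooth} and the $C^1$ bound on $\widetilde U$. The jump of $\e\Theta\nabla U$ across $C_0$ is $\nu\otimes Y_1$, so Lemma \ref{L:jets} completes 2).

For 3), use the variable $x/(1+t)$ and the time $\tau\ge1$. Particles follow the vector field $v-x/(1+t)$. Its Lipschitz constant, and its size on bounded sets, are $O(e^{-\delta\tau})$. So its flow and the inverse flow converge locally uniformly to bi-Lipschitz maps. Along the flow, $e^{d\tau}\rho$ has logarithmic derivative $d-(1+t)\dv v=O(e^{-\delta\tau})$ in the gas. Hence it converges uniformly, with a positive limit on each particle of the gas. The limit of the boundary is read off from the formula for $\cV$.\qed

\medskip
We record one more consequence of \eqref{grad} and $W=W_0+O(\tau)$. For any fan with fixed $\e>0$, as $t\to0$,
\begin{equation}\label{small}
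\nabla v=\frac{n\otimes n}{(1+a)t}+O(1),\qquad\nabla c=-\frac{a\,n}{(1+a)t}+O(1),\qquad s=\mathring s(y)+O(t).
\end{equation}

\section{Uniqueness among admissible solutions}

We prove part 4) by the relative energy method \cite{Da}, which was applied to plane rarefaction waves in \cite{CC,FKV}. Bars denote the solution just constructed, and $(\rho,v,s)$ is an admissible solution on $[0,T]$ with the same data. Put
\[
u=v-\bar v,\quad\varsigma=s-\bar s,\quad\vartheta=\frac{\bar c^2}{\gamma(\gamma-1)},\quad
\Pi=p-\bar p-\bar c^2(\rho-\bar\rho)-\frac{\bar c^2}\gamma\rho\varsigma,
\]
and $\mathcal R=\frac12\rho|u|^2+\frac\Pi{\gamma-1}$. When $\rho,\bar\rho>0$, the weighted arithmetic--geometric mean inequality gives
\begin{equation}\label{Pi}
\Pi=\frac{\rho\bar c^2}\gamma\Big[\Big(\frac\rho{\bar\rho}\Big)^{\gamma-1}e^\varsigma+(\gamma-1)\frac{\bar\rho}\rho-\gamma-\varsigma\Big]\ge\rho\bar c^2\Big(e^{\varsigma/\gamma}-1-\frac\varsigma\gamma\Big).
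\end{equation}
If $\bar\rho=0$ then $\Pi=p$, and if $\rho=0$ then $\Pi=(\gamma-1)\bar p$. Thus $\mathcal R\ge0$, and $\mathcal R=0$ only when the two states have the same $(\rho,\rho v,\rho s)$. Since $\varsigma$ is bounded, $\rho\bar c^2\varsigma^2\lesssim\Pi$.

Let $\bar B=\p_t+\bar v\cdot\nabla$. Almost everywhere, including in the vacuum,
\[
\bar B\bar v=-\gamma\nabla\vartheta+\vartheta\nabla\bar s,\quad\bar B\vartheta=-(\gamma-1)\vartheta\dv\bar v,\quad\bar B\bar s=0,\quad\bar B\bar p=-\gamma\bar p\dv\bar v.
\]
Test the momentum equation with $\bar v$, the mass equation with $\frac12|\bar v|^2-\gamma\vartheta+\vartheta\bar s$, and the inequality for $\rho s$ with $\vartheta\ge0$. These functions are allowed because they are locally bounded and locally $W^{1,1}$ up to $t=0$. Combining the results with the energy inequality, we obtain for almost every $t$
\begin{equation}\label{rel}
\int\mathcal R(t)\,dx\le-\int_0^t\!\!\int\big(\rho\,u\otimes u:\nabla\bar v+\Pi\dv\bar v+\rho\varsigma\,u\cdot\nabla\vartheta\big)\,dx\,dt' .
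\end{equation}
Wherever $\nabla\bar v$ and $\nabla\bar c$ are bounded, the integrand is $O(\mathcal R)$. It remains to consider the wave for small $t$. There, by \eqref{small}, the integrand equals
\begin{equation}\label{sing}
\frac1{(1+a)t}\Big[\rho(u\cdot n)^2+\Pi-\frac{\bar c}\gamma\rho\varsigma\,u\cdot n\Big]+O(\mathcal R).
\end{equation}

We now use Tadmor's minimum entropy principle \cite{Ta}. Take $\chi(s)=\min\{s-s_*,0\}$ and integrate over a backward truncated cone whose slope exceeds $|v|$ on the support of $\rho$. If $s_0\ge s_*$ on the part of the base where $\rho_0>0$, this shows that $s\ge s_*$ almost everywhere in the cone where $\rho>0$. Hence $\varsigma\ge-Ct\ge-\gamma$ in the wave, for small $t$ and where $\rho>0$.

Since $e^x-1-x\ge x^2/4$ for $x\ge-1$, \eqref{Pi} gives $\Pi\ge\rho\bar c^2\varsigma^2/(4\gamma^2)$. So the bracket in \eqref{sing} is nonnegative. Now \eqref{rel} and Gronwall's inequality give $\mathcal R=0$. This finishes the proof of Theorem \ref{main}.\qed

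\section{Breakdown without pinching}

We prove Theorem \ref{blow}. Short-time existence is Proposition \ref{P:local}. Let $\e\le\lambda^2$, and suppose that there is a fan on $[0,\infty)$.

The core is isentropic and irrotational. The jump of $\nabla U$ across $C_0$ is a multiple of $\nu\otimes\br$, so the vorticity vanishes on both sides of $C_0$. All particle paths in the wave start on $C_0$. Hence the wave is isentropic and irrotational as well.

Follow the particle of $\cV$ that starts at $y=(\sqrt{1-\lambda},-\sqrt\lambda,0,\dots,0)$. Along it, let $G=\nabla v$ and $\nabla c$ denote the limits from the gas side. We differentiate the Euler equations and let $z\to0$. By \eqref{vac}, second derivatives multiplied by $z$ tend to zero. With dots for $t$-derivatives, we obtain
\begin{equation}\label{front}
\dot G=-G^2-a^{-1}\nabla c\otimes\nabla c,\qquad(\nabla c)^{\boldsymbol\cdot}=-G\nabla c-a(\tr G)\nabla c .
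\end{equation}
The matrix $G$ is symmetric and $\dot G\le-G^2$. A negative eigenvalue would reach $-\infty$ in finite time. Therefore $G\ge0$ for all $t>0$.

Let $n_t$ be the outer unit normal of the front. Write $\nabla c=-ak\,n_t$, $g=n_t\cdot Gn_t$ and $\vartheta=\tr G-g$. By \eqref{small}, both $g$ and $k$ equal $\frac1{(1+a)t}+O(1)$ as $t\to0$. By \eqref{front}, $k>0$, $\dot n_t=-(Gn_t-gn_t)$, and
\[
\dot g=-g^2-3|Gn_t-gn_t|^2-ak^2,\qquad\dot k=-\big((1+a)g+a\vartheta\big)k .
\]
It follows that
\begin{equation}\label{gk}
(g-k)^{\boldsymbol\cdot}\le-k\big((1-a)(g-k)-a\vartheta\big).
\end{equation}

We restrict to $0<t\le t_1:=3/a$, and from here on constants depend only on $d$ and $\gamma$. The front is the image of the unit sphere under $I+t(\nabla v_*+\frac\e aI)$. So $n_t=e_1+O(\sqrt\lambda)$. The quantity $\vartheta$ is the tangential divergence of the velocity of the front, and therefore $\vartheta=O(\lambda)$. Choose $C>0$ with $a\vartheta\le(1-a)C\lambda$.

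Near $t=0$, the function $g-k$ is bounded and $k$ is not integrable. Hence \eqref{gk} forces $g-k\le C\lambda$. Wherever $g>C\lambda$, we then have $\dot g\le-(1+a)(g-C\lambda)^2$. This gives
\begin{equation}\label{trG}
\tr G\le\frac1{(1+a)t}+O(\lambda).
\end{equation}

Finally, transport the tangent vector $T_0=(\sqrt\lambda,\sqrt{1-\lambda},0,\dots,0)$ along the front. We get $T=T_0+t(\nabla v_*+\frac\e aI)T_0$ and $GT=\dot T$. Therefore
\[
|GT|^2=\lambda+O(\lambda^2),\qquad T\cdot GT=(2+t)\lambda+O(\lambda^2).
\]
Since $G\ge0$, we have $|GT|^2\le(\tr G)\,T\cdot GT$. At $t=t_1$, \eqref{trG} now gives
\[
1\le\frac{2+t_1}{3+t_1}+O(\lambda),
\]
which is false for small $\lambda$. This proves Theorem \ref{blow}.\qed

\end{document}
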